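\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Shear-thinning fluids in the critical Lebesgue space]{Well-posedness of shear-thinning power-law fluids in the critical Lebesgue space on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study incompressible fluids with stress $|Du|^{p-2}Du$ in $\R^3$. For every $7/5<p<2$ we extend Kato's $L^3$-theorem for the Navier--Stokes equations to these fluids: the Cauchy problem is locally well-posed in the scale-invariant space $L^q(\R^3)$, $q=3(3-p)/(p-1)$, and globally well-posed for small data. Uniqueness holds among weak solutions that are bounded in $L^q$. We also treat small data in a critical Morrey space and obtain forward self-similar solutions. The main step is a local estimate for the time derivative of the velocity which is not affected by the singularity of the viscosity. A covering by balls whose radii depend on the data converts it into an $L^q$-estimate.
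\end{abstract}

\maketitle

\section{\bf Introduction}

Many liquids, among them polymer solutions, blood and paints, flow more easily the faster they are sheared. The simplest description of this behavior is the power law of Ostwald and de Waele. If $u$ is the velocity and $Du=\frac12(\nabla u+\nabla u^T)$ the rate of strain, the viscous stress is $S(Du)$, where
\[
S(A)=|A|^{p-2}A .
\]
The fluid is shear-thinning for $1<p<2$ and Newtonian for $p=2$. With $\pi$ denoting the pressure, its motion in $\R^3$ is governed by
\begin{align}
&\partial_tu+\dv(u\otimes u)+\nabla\pi=\dv S(Du),\label{eq1}\\
&\dv u=0,\qquad u(\cdot,0)=u_0.\label{eq2}
\end{align}

The analysis of such models goes back to Ladyzhenskaya \cite{La} and Lions \cite{Li}, who constructed weak solutions for $p\ge11/5$. Diening--R\r{u}\v{z}i\v{c}ka--Wolf \cite{DRW} reached $p>6/5$, and Pokorn\'y \cite{Po} studied the problem in the whole space. Burczak--Modena--Sz\'ekelyhidi \cite{BMS} showed that on the torus Leray--Hopf solutions are not unique for $p<6/5$, and distributional solutions are not unique for $p<11/5$.

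Strong solutions have been constructed from regular data. In the periodic case with $p>5/3$, they exist for a short time if $u_0\in W^{1,2}$, and for all time if this norm is small; see M\'alek--Ne\v{c}as--Rokyta--R\r{u}\v{z}i\v{c}ka \cite{MNRR}. Diening--R\r{u}\v{z}i\v{c}ka \cite{DR} lowered the exponent for local existence to $p>7/5$ when the viscosity is bounded. Berselli--Diening--R\r{u}\v{z}i\v{c}ka \cite{BDR} extended this to the pure power law, for periodic data with $u_0\in W^{2,2}$ and $\dv S(Du_0)\in L^2$. If $p\le3/2$, the last condition fails even for some smooth fields, for instance those equal to $(x_2^2,0,0)$ near the origin.

For $p=2$ much more is known. Kato \cite{Ka} proved local well-posedness in the scale-invariant space $L^3(\R^3)$, and global well-posedness for small data. Uniqueness was later obtained without auxiliary norms \cite{KS,FLT}, and the theory was extended to Morrey spaces \cite{Ka2} and to $BMO^{-1}$ \cite{KT}. The system \eqref{eq1}--\eqref{eq2} also has a scaling, namely
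\begin{equation}\label{scal}
u^\lambda(x,t)=\lambda^\alpha u(\lambda x,\lambda^{1+\alpha}t),\qquad\alpha=\frac{p-1}{3-p}.
\end{equation}
The only Lebesgue norm of the data that it preserves is the one with exponent
\[
q=\frac3\alpha=\frac{3(3-p)}{p-1}.
\]
Conditional regularity criteria invariant under \eqref{scal} were proved by Zhang--Wang \cite{ZW} and recently by Liu--Shi \cite{LS}. To our knowledge, however, well-posedness in $L^q(\R^3)$ has not been established for any $p\ne2$. Kato's method does not apply, since there is no linear semigroup. Testing the equation with $|u|^{q-2}u$ does not help either: the stress controls only $Du$, and the pressure is as large as the stress.

In this paper we prove Kato's theorem for the whole shear-thinning range of \cite{DR,BDR}. From now on
\[
\tfrac75<p<2,\qquad\text{so that}\qquad\tfrac14<\alpha<1,\quad3<q<12 .
\]
The length which \eqref{scal} associates with a time $t$ is $\ell(t)=t^{(3-p)/2}$. We set $V(A)=|A|^{(p-2)/2}A$ and
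\[
\|f\|_{\M}=\sup_{x,\,R>0}R^{\alpha-1}\|f\|_{L^3(B_R(x))},\qquad
\mu_T(f)=\sup_{x,\,0<R\le\ell(T)}R^{\alpha-\frac32}\|f\|_{L^2(B_R(x))}.
\]
Then $\mu_T(f)\le C\|f\|_\M\le C\|f\|_{L^q}$, and $\mu_T(f)\to0$ as $T\to0$ for each $f\in L^q$. The Morrey space $\M$ contains $L^{q,\infty}$. Regularity at positive times is measured by
\[
K_R(f)=R^{\alpha-\frac14}\sup_Q\big(\|f\|_{L^{12}(Q)}+\|Df\|_{L^{12/5}(Q)}\big),\qquad
[u]_T=\sup_{0<t\le T}K_{\ell(t)}(u(t)),
\]
where $Q$ runs over the axis-parallel cubes of side $R$. All these quantities are compatible with \eqref{scal}.

\smallskip
\noindent{\bf Definition.} {\it A weak solution of \eqref{eq1}--\eqref{eq2} on $[0,T]$ is a divergence-free field $u\in C([0,T];L^2_{loc}(\R^3))$ with $u(0)=u_0$ and
\[
\sup_{0\le t\le T}\|u(t)\|_\M+\int_0^T\!\!\int_{\R^3}\frac{|Du|^p}{(1+|x|)^4}\,dx\,dt<\infty,
\]
which satisfies \eqref{eq1} against all divergence-free test fields in $C_c^\infty(\R^3\times(0,T))$. It is global if this holds for every $T$.}
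\smallskip

Our existence theorem reads as follows.

\begin{theorem}\label{thm1}
There are $\varepsilon_0>0$ and $C$, depending only on $p$, with the following property. Let $u_0\in L^q(\R^3)$ be divergence-free, and let $T>0$ satisfy
\begin{equation}\label{small}
\mu_T(u_0)\le\varepsilon_0,
\end{equation}
as every sufficiently small $T$ does. Then \eqref{eq1}--\eqref{eq2} has a weak solution $u$ on $[0,T]$ such that
\begin{itemize}
\item[(i)] $u\in C([0,T];L^q(\R^3))$ and $\|u(t)\|_{L^q}\le C\|u_0\|_{L^q}$ for $0\le t\le T$;
\item[(ii)] $[u]_t\le C\mu_t(u_0)^{3/4}$ for $0<t\le T$;
\item[(iii)] $\partial_tu\in L^\infty(t_0,T;L^2_{loc})$ and $\partial_tV(Du)\in L^2(t_0,T;L^2_{loc})$ for $0<t_0<T$.
\end{itemize}
\end{theorem}

The proof uses only $L^2$-energy methods. The technique of recovering a critical Lebesgue norm from local $L^2$-estimates at the diffusive scale, by interpolation and covering, was used by Hong--Mei \cite{HM} for the Ericksen--Leslie system. There the balls of the covering have a common radius. Here the diffusive scale depends on the amplitude: as in DiBenedetto's intrinsic geometry \cite{DiB}, an amplitude $\Lambda$ and a radius $R$ are matched at time $t$ when $\Lambda^{2-p}R^p=t$. We select such a ball around each point and bound the solution on it by a maximal function of $u_0$. The localization uses weighted energies and an expansion of the pressure of the kind known for the Navier--Stokes equations \cite{LR,FL}. The flux of energy is absorbed in the way familiar from fast diffusion \cite{HP}.

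The main difficulty is to obtain enough regularity on these balls. Differentiation in space gives $u(t)\in W^{1,2}\subset L^6$, which is too weak for $p<5/3$. Differentiation in time, as in \cite{DR,BDR}, is strong enough, but after localization it produces a flux term containing $\partial_tS(Du)$. The dissipation does not control this factor, because the viscosity is infinite where $Du=0$. We estimate only the time integral of the flux, and we distribute its two time derivatives unequally. The dissipation controls $2/p'$ time derivatives of $S(Du)$, where $p'=p/(p-1)$, and we show that it controls $3/2$ time derivatives of $u$. The sum exceeds $2$ when $p>4/3$, and this closes the estimate. A gain of half a derivative for $\partial_tu$ in degenerate parabolic systems was found by Frehse--Schwarzacher \cite{FS}; for interior time regularity of the symmetric $p$-Laplacian see Burczak--Kaplick\'y \cite{BK}.

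For small data, \eqref{small} holds for all $T$.

\begin{cor}\label{cor}
If $u_0$ is divergence-free and $\|u_0\|_{L^q}$ is smaller than a constant depending only on $p$, then there is a global weak solution $u\in C([0,\infty);L^q(\R^3))$ satisfying {\rm(i)--(iii)} for all $T$. Moreover, $\|u(t)\|_{L^q}\to0$ as $t\to\infty$.
\end{cor}

Our second result is uniqueness. It requires neither smallness nor the regularity in (ii) and (iii).

\begin{theorem}\label{thm2}
For any $T>0$, two weak solutions in $L^\infty(0,T;L^q(\R^3))$ with the same initial data coincide. On the set of divergence-free data satisfying \eqref{small}, the map $u_0\mapsto u$ is continuous from $L^q$ to $C([0,T];L^q)$.
\end{theorem}

The same estimates cover data such as $|u_0(x)|\le\varepsilon|x|^{-\alpha}$.

\begin{theorem}\label{thm3}
If $u_0$ is divergence-free and $\|u_0\|_\M$ is smaller than a constant depending only on $p$, then there is exactly one global weak solution with $\sup_T[u]_T\le1$. It satisfies $\|u(t)\|_\M\le C\|u_0\|_\M$. If $u_0$ is homogeneous of degree $-\alpha$, then $u$ is self-similar:
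\[
u(x,t)=t^{-\frac{p-1}2}\,u\big(t^{-\frac{3-p}2}x,1\big).
\]
\end{theorem}

\begin{remark}
A bound for $\partial_tu$ in $L^2$ gives $Du\in L^{6(p-1)}$, while the scale-invariant exponent for $Du$ is $3(3-p)/2$. These exponents lie on either side of $12/5$ and meet at $p=7/5$. This explains both our range of $p$ and the choice of $K_R$. We make no claim for $p\le7/5$ or for $p>2$.
\end{remark}

Section 2 introduces an approximate system and proves the weighted estimates for the pressure, the convective term and the energy. Section 3 contains the estimates for $\partial_tu$ and $Du$. Theorem \ref{thm1} and Corollary \ref{cor} are proved in Section 4, and Theorems \ref{thm2} and \ref{thm3} in Section 5.

\section{\bf Weighted local estimates}

Constants $c,C>0$ depend only on $p$ unless we say otherwise, and $a\sim b$ means $ca\le b\le Ca$. For symmetric matrices $A,B$ one has (see \cite{DE})
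\begin{equation}\label{alg}
\begin{gathered}
|S(A)-S(B)|\sim(|A|+|B|)^{p-2}|A-B|,\\
|V(A)-V(B)|\sim(|A|+|B|)^{\frac{p-2}2}|A-B|,\\
(S(A)-S(B)):(A-B)\sim|V(A)-V(B)|^2 .
\end{gathered}
\end{equation}
Since $S$ is H\"older continuous with exponent $p-1$, it follows that
\begin{equation}\label{SV}
|S(A)-S(B)|^{p'}\le C|V(A)-V(B)|^2 .
\end{equation}
Moreover, every finite set $\mathcal A$ of symmetric matrices satisfies
\begin{equation}\label{diam}
\diam S(\mathcal A)\cdot\diam\mathcal A\le C\,(\diam V(\mathcal A))^2 .
\end{equation}
To see this, compare each element of $\mathcal A$ with an element of largest norm $a$. By \eqref{alg}, $\diam S(\mathcal A)\sim a^{p-2}\diam\mathcal A$ and $\diam V(\mathcal A)\sim a^{(p-2)/2}\diam\mathcal A$.

We write $s'$ for the dual exponent and $s^*=3s/(3-s)$, and we put
\[
m=\frac{3(3-p)}2,\qquad\frac1r=\frac12+\frac{2-p}{2m},\qquad\theta=\frac1p-\frac12,\qquad\kappa=\frac1\theta-3 .
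\]
Then
\begin{equation}\label{exp}
m<\frac{12}5,\quad m^*=q,\quad\frac1q+\frac1{r^*}=\frac1{r'},\quad p',r'\in(2,4),\quad\frac1{p'}+\theta=\frac12,\quad\kappa>0 .
\end{equation}
On a cube or ball $Q$ of fixed size we have the Korn--Sobolev inequality
\begin{equation}\label{korn}
\|w\|_{L^{s^*}(Q)}+\|\nabla w\|_{L^s(Q)}\le C_s\big(\|Dw\|_{L^s(Q)}+\|w\|_{L^1(Q)}\big),\qquad1<s<3 .
\end{equation}

For $x_0\in\R^3$ and $R>0$, let
\[
\rho(x)=(R^2+|x-x_0|^2)^{1/2},\qquad\omega=\omega_{x_0,R}=(R/\rho)^4 .
\]
Then $|\nabla\omega|\le4\omega/\rho$, so $\omega$ is comparable to a constant on any set of diameter at most $CR$. We denote the norm of $L^s(\omega\,dx)$ by $\|\cdot\|_{s,\omega}$ and abbreviate $\|\cdot\|=\|\cdot\|_{2,\omega}$. The pressure belonging to a symmetric tensor $F$ is $\Pi F=\Delta^{-1}\dv\dv F$. Our weight is integrable, hence not a Muckenhoupt weight, but $\Pi$ is bounded modulo constants.

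\begin{lemma}\label{pres}
For $1<s<\infty$ and $F\in L^s(\R^3)$,
\[
\Big\|\Pi F-\fint_{B_R(x_0)}\Pi F\Big\|_{s,\omega}\le C_s\|F\|_{s,\omega}.
\]
Hence $\Pi$ extends to a bounded operator from $L^s(\omega)$ to $L^s(\omega)/\R$.
\end{lemma}

\begin{proof}
We may take $x_0=0$ and $R=1$. For $k\ge0$ let $B^k=B_{2^k}(0)$ and $a_k=(\fint_{B^k}|F|^s)^{1/s}$. Then $\|F\|_{s,\omega}^s\sim\sum_k2^{-k}a_k^s$. We apply the Calder\'on--Zygmund theorem to the part of $F$ in $B^{k+1}$. For the remaining part we use that the gradient of the kernel is $O(|x|^{-4})$. This gives
\[
\Big(\fint_{B^k}\Big|\Pi F-\fint_{B^k}\Pi F\Big|^s\Big)^{1/s}\le C_s\sum_{j\ge k}2^{k-j}a_j .
\]
Adding the differences of consecutive means, we get
\[
\Big(\fint_{B^k}\Big|\Pi F-\fint_{B^0}\Pi F\Big|^s\Big)^{1/s}\le C_s\sum_{j\ge0}\min\{1,2^{k-j}\}\,a_j .
\]
The sequence $2^{-n/s}\min\{1,2^n\}$ is summable over $n\in\mathbb Z$. The lemma follows from Young's inequality for convolutions.
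\end{proof}

For a symmetric tensor $F$ and a divergence-free field $z$, define
\[
\E(F,z)=\int\big(Fz-(\Pi F)z\big)\cdot\nabla\omega\,dx,\qquad\B(F,z)=\int F:Dz\,\omega\,dx+\E(F,z).
\]
The constant in $\Pi F$ is irrelevant, since $\int z\cdot\nabla\omega=0$. Lemma \ref{pres} gives $|\E(F,z)|\le C_s\|F\|_{s,\omega}\|z/\rho\|_{s',\omega}$. As $\int\rho^{-1/\theta}\omega\,dx\le CR^{-\kappa}$, H\"older's inequality yields
\begin{align}
|\E(F,z)|&\le C_sR^{-1}\|F\|_{s,\omega}\|z\|_{s',\omega},\label{E1}\\
|\E(F,z)|&\le CR^{-\kappa\theta}\|F\|_{p',\omega}\|z\|.\label{E2}
\end{align}
Suppose that $F\in L^{p'}(\omega)$, $z\in L^2(\omega)$, $Dz\in L^p(\omega)$, and that $f=\dv F-\nabla\Pi F$ belongs to $L^2(\omega)$. Mollifying $z$ and cutting off at infinity, we may integrate by parts:
\begin{equation}\label{ibp}
\int f\cdot z\,\omega\,dx=-\B(F,z).
\end{equation}

Let $J$ be convolution with $j_\delta=\delta^{-3}j(\cdot/\delta)$, where $j$ is a fixed smooth, even probability density supported in the unit ball. We set
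\[
N(u)=J(Ju\otimes Ju),\qquad d(u,v)=\|V(Du)-V(Dv)\|+\|u-v\| .
\]

\begin{lemma}\label{conv}
Let $R\ge1$, and let $u_1,\dots,u_4$ be divergence-free with $K_1(u_i)\le\beta\le1$. Then
\begin{equation}\label{cub}
\int|u_1|^3\omega\,dx\le C\beta\,d(u_1,0)^2 .
\end{equation}
If $\delta\le1$, then also
\begin{equation}\label{form}
|\B(N(u_1)-N(u_2),u_3-u_4)|\le C\beta\,d(u_1,u_2)\,d(u_3,u_4).
\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ be a unit cube and $w=u_i-u_j$. By \eqref{alg} and H\"older's inequality,
\[
\|Dw\|_{L^r(Q)}\le C\|V(Du_i)-V(Du_j)\|_{L^2(Q)}\big\||Du_i|+|Du_j|\big\|_{L^m(Q)}^{(2-p)/2}.
\]
The last factor is bounded because $m<12/5$. Hence \eqref{korn} gives
\begin{equation}\label{cube}
\|Dw\|_{L^r(Q)}+\|w\|_{L^{r^*}(Q)}\le C\big(\|V(Du_i)-V(Du_j)\|_{L^2(Q)}+\|w\|_{L^2(Q)}\big).
\end{equation}
This also holds with $u_j$ replaced by $0$. By \eqref{exp},
\[
\int_Q|u_1|^3\le\|u_1\|_{L^q(Q)}\|u_1\|_{L^{r^*}(Q)}\|u_1\|_{L^r(Q)}\le\beta\|u_1\|_{L^{r^*}(Q)}^2 .
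\]
Summing with the weight $\omega$ over a partition of $\R^3$ into unit cubes proves \eqref{cub}.

Now let $w=u_1-u_2$ and $F=N(u_1)-N(u_2)=J(Jw\otimes Ju_1+Ju_2\otimes Jw)$. By \eqref{exp},
\[
\|F\|_{L^2(Q)}\le\|F\|_{L^{r'}(Q)}\le C\beta\|w\|_{L^{r^*}(5Q)}.
\]
We bound $\int_Q|F||D(u_3-u_4)|$ by H\"older's inequality with exponents $r'$ and $r$, and we bound $\E(F,u_3-u_4)$ by \eqref{E1} with $s=2$. Then \eqref{form} follows from \eqref{cube} and the Cauchy--Schwarz inequality for the sum over $Q$.
\end{proof}

We now introduce the approximate system. Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $L^2_\sigma$ be the space of divergence-free fields in $L^2(\R^3)$, and let $\mathbb P$ be the Leray projection. For $u_0\in L^2_\sigma$ and $\delta>0$, consider
\begin{equation}\label{app}
\partial_tu=\mathbb P\dv\big(S(Du)-G\big),\qquad G(t)=\chi(\ell(t)/\delta)\,N(u(t)),\qquad u(0)=u_0 .
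\end{equation}
The scaling \eqref{scal} preserves \eqref{app} and replaces $\delta$ by $\delta/\lambda$. Note that $G(t)=0$ when $\ell(t)\le\delta$, and that $|\frac d{dt}\chi(\ell(t)/\delta)|\le C/t$.

The operator $-\mathbb P\dv S(Du)$ is the subdifferential of the functional $\Phi(u)=\frac1p\int|Du|^p$, which is convex, lower semicontinuous and densely defined on $L^2_\sigma$. We use the following facts from \cite[Chapter III]{Br}. For $g\in L^2(0,T;L^2_\sigma)$, the problem $\partial_tu+\partial\Phi(u)\ni g$, $u(0)=u_0$, has a unique solution $u\in C([0,T];L^2_\sigma)$, and $\sqrt t\,\partial_tu\in L^2(0,T;L^2_\sigma)$. The map $g\mapsto u$ is nonexpansive from $L^1(0,T;L^2_\sigma)$ to $C([0,T];L^2_\sigma)$. If $g\in W^{1,1}_{loc}((0,T];L^2_\sigma)$, then $u$ is locally Lipschitz on $(0,T]$.

The map $u\mapsto\mathbb P\dv N(u)$ is Lipschitz on bounded subsets of $L^2_\sigma$, and its value is orthogonal to $u$. The contraction principle and the energy inequality therefore give a unique global solution of \eqref{app}, which is locally Lipschitz from $(0,\infty)$ to $L^2_\sigma$. We call it an \emph{approximate solution}, and we write $S=S(Du)$ and $V=V(Du)$. By \eqref{alg}, the unweighted energy identity for $u(t)-u(t-\tau)$ bounds the time difference quotients of $V$. Thus
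\begin{equation}\label{qual}
\partial_tu\in L^\infty_{loc}((0,\infty);L^2(\R^3)),\qquad V\in W^{1,2}_{loc}((0,\infty);L^2(\R^3)).
\end{equation}

Until the end of Section 3, $u$ is an approximate solution. Our estimates are proved under the assumption
\begin{equation}\label{A}
R\ge1,\qquad\text{and either}\quad\delta\ge1\quad\text{or}\quad[u]_1\le\eta .
\end{equation}
Here $\eta>0$ depends only on $p$; it will be decreased finitely many times. If $\delta\ge1$, then $G=0$ on $(0,1]$. The bound on $[u]_1$ is used only for terms containing $G$, so in estimating those terms we may assume $\delta<1$ and $[u]_1\le\eta$. We put
\[
Y=\|u_0\|^2+R^{-\kappa}.
\]

\begin{prop}\label{energy}
Assume \eqref{A}. For almost every $t\in(0,1)$,
\begin{equation}\label{en}
\frac d{dt}\|u\|^2+\|V\|^2\le Ct^{\frac{1-p}2}\|u\|^2+CR^{-\kappa}.
\end{equation}
In particular, $\sup_{0\le t\le1}\|u(t)\|^2+\int_0^1\|V\|^2dt\le CY$.
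\end{prop}

\begin{proof}
By \eqref{ibp},
\[
\frac12\frac d{dt}\|u\|^2+\|V\|^2=-\E(S,u)+\B(G,u).
\]
From \eqref{E2}, \eqref{exp} and Young's inequality we get
\[
|\E(S,u)|\le CR^{-\kappa\theta}\|V\|^{2/p'}\|u\|\le\tfrac14\|V\|^2+C\|u\|^2+CR^{-\kappa}.
\]
If $G(t)\ne0$, then $\delta\le\ell(t)\le R$. Therefore
\begin{align*}
|\nabla J(\omega u)-\omega\nabla Ju|(x)&\le\int|\nabla j_\delta(h)|\,|\omega(x-h)-\omega(x)|\,|u(x-h)|\,dh\\
&\le\frac CR\,\omega(x)\fint_{B_\delta(x)}|u| .
\end{align*}
We also have
\begin{gather*}
\int N(u):\nabla(\omega u)=\int Ju\otimes Ju:\nabla J(\omega u),\\
\int Ju\otimes Ju:\nabla Ju\;\omega=-\frac12\int|Ju|^2Ju\cdot\nabla\omega .
\end{gather*}
Treating the pressure by Lemma \ref{pres} with $s=3/2$, we conclude that $|\B(G,u)|\le CR^{-1}\int|u|^3\omega$.

Now rescale $u(t)$ by $\lambda=\ell(t)$. The rescaled weight has radius $R/\ell(t)\ge1$, so \eqref{cub} applies. In the original variables it reads
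\[
\int|u(t)|^3\omega\,dx\le C\eta\,\ell(t)\big(\|V\|^2+t^{-1}\|u\|^2\big).
\]
Since $\ell(t)/t=t^{(1-p)/2}$, this proves \eqref{en} for small $\eta$. The last assertion follows from Gronwall's lemma.
\end{proof}

\section{\bf Higher order estimates}

We begin with the local estimate for the time derivative.

\begin{lemma}\label{key}
Assume \eqref{A}. Then
\[
\esssup_{3/4\le t\le1}\big(\|\partial_tu\|^2+\|V\|^2\big)+\int_{3/4}^1\|\partial_tV\|^2dt\le CY .
\]
\end{lemma}

\begin{proof}
For $1/2\le\sigma\le3/4$ let
\[
Z(\sigma)=Y+\esssup_{\sigma\le t\le1}\|\partial_tu\|^2+\int_\sigma^1\|\partial_tV\|^2dt ,
\]
which is finite by \eqref{qual}. Fix $1/2\le\sigma<\bar\sigma\le3/4$ and put
\[
Z=Z(\sigma),\quad W=Z^{1-\theta}Y^\theta,\quad\tau_0=\tfrac12(\bar\sigma-\sigma),\quad E(t)=\|u(t)\|^2+\|V(t)\|^2+R^{-\kappa}.
\]
By Proposition \ref{energy}, $\int_0^1E\,dt\le CY$, and hence $\sup_{[\sigma,1]}E\le CZ$. We shall show that
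\begin{equation}\label{iter}
Z(\bar\sigma)\le C\tau_0^{-1}W .
\end{equation}

Write $\Delta_\tau f(t)=f(t)-f(t-\tau)$ and $d_\tau=\|\Delta_\tau V\|+\|\Delta_\tau u\|$. For $1/2\le t\le1$ the bound $[u]_1\le\eta$ implies $K_1(u(t))\le C\eta\le1$. Hence \eqref{form} and the bound on the derivative of $\chi(\ell(t)/\delta)$ give
\begin{align}
|\B(G(t),\Delta_\tau u(t))|&\le C\eta\,E(t)^{1/2}d_\tau(t),\label{G0}\\
|\B(\Delta_\tau G(t'),\Delta_\tau u(t))|&\le C\eta\,\big(d_\tau(t')+\tau E(t')^{1/2}\big)\,d_\tau(t)\label{G1}
\end{align}
for $t,t'\in[\sigma+\tau,1]$.

\smallskip
\noindent{\it Step 1. Second differences of $u$.} For $0<\tau\le\tau_0$ and $\sigma+2\tau\le t\le1$, let
\[
h_\tau(t)=\tau\int_{t-2\tau}^t\|\partial_tV\|^2dt'+\tau^2Z,\qquad\text{so that}\qquad\int_{\sigma+2\tau}^1h_\tau\,dt\le3\tau^2Z .
\]
For all $t',t''\in[t-2\tau,t]$ we have
\begin{equation}\label{h}
d(u(t'),u(t''))^2+\|S(t')-S(t'')\|_{p',\omega}^{p'}+\tau^2E(t')\le Ch_\tau(t),
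\end{equation}
where we used \eqref{SV}. Let $z=\Delta_\tau^2u(t)=\int_{t-\tau}^t\partial_t\Delta_\tau u(t')\,dt'$. By \eqref{ibp},
\[
\|z\|^2=-\int_{t-\tau}^t\B\big(\Delta_\tau S(t')-\Delta_\tau G(t'),z\big)\,dt' .
\]
At each point $x$, apply \eqref{diam} to the values of $Du$ at the five times $t$, $t-\tau$, $t-2\tau$, $t'$ and $t'-\tau$. Together with \eqref{h}, this yields
\[
\int|\Delta_\tau S(t')|\,|Dz|\,\omega\,dx\le Ch_\tau(t).
\]
By \eqref{E2}, $|\E(\Delta_\tau S(t'),z)|\le CY^\theta h_\tau(t)^{1/p'}\|z\|$. Since $z=\Delta_\tau u(t)-\Delta_\tau u(t-\tau)$, \eqref{G1} gives $|\B(\Delta_\tau G(t'),z)|\le Ch_\tau(t)$. Consequently
\[
\|\Delta_\tau^2u(t)\|^2\le C\tau h_\tau(t)+C\tau^2Y^{2\theta}h_\tau(t)^{2/p'}.
\]
We integrate in $t$ and use $2<p'<4$, $Y\le Z$ and $2/p'+2\theta=1$. The result is
\begin{equation}\label{second}
\int_{\sigma+2\tau}^1\|\Delta_\tau^2u\|^2dt\le C\big(\tau^3+\tau^{2+4/p'}\big)Z\le C\tau^3Z .
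\end{equation}

\smallskip
\noindent{\it Step 2. The flux.} Let $\sigma+\tau_0\le t_0<t_1\le1$. For $0<\tau\le\tau_0$ define
\[
e_\tau(t)=\E(\Delta_\tau S(t),\Delta_\tau u(t)),\qquad I(\tau)=\tau^{-2}\int_{t_0}^{t_1}e_\tau\,dt .
\]
For $t\ge\sigma+\tau$ we have $\|\Delta_\tau V(t)\|^2\le\tau Z$ and $\|\Delta_\tau u(t)\|\le\tau Z^{1/2}$. So \eqref{E2} and \eqref{SV} imply
\begin{equation}\label{esup}
|e_\tau(t)|\le C\tau^{1+1/p'}W .
\end{equation}
In particular, $|I(\tau_0)|\le C\tau_0^{-1}W$. Since $\E$ is bilinear,
\[
2e_\tau(t)+2e_\tau(t-\tau)=e_{2\tau}(t)+\E(\Delta_\tau^2S(t),\Delta_\tau^2u(t)).
\]
Let $2\tau\le\tau_0$. Integrating this identity over $(t_0,t_1)$, we find
\[
4\tau^2\big(I(\tau)-I(2\tau)\big)=2\int_{t_1-\tau}^{t_1}e_\tau\,dt-2\int_{t_0-\tau}^{t_0}e_\tau\,dt+\int_{t_0}^{t_1}\E(\Delta_\tau^2S,\Delta_\tau^2u)\,dt .
\]
The first two integrals are controlled by \eqref{esup}. By \eqref{E2}, \eqref{h} and \eqref{second}, the modulus of the third is at most
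\[
CY^\theta\int_{t_0}^{t_1}h_\tau^{1/p'}\|\Delta_\tau^2u\|\,dt\le CY^\theta(\tau^2Z)^{1/p'}(\tau^3Z)^{1/2}.
\]
Hence
\[
|I(\tau)-I(2\tau)|\le C\big(\tau^{1/p'}+\tau^{2/p'-1/2}\big)W .
\]
Both exponents are positive, since $p'<4$. Summing over $\tau=2^{-k}\tau_0$, we obtain
\begin{equation}\label{flux}
|I(2^{-k}\tau_0)|\le C\tau_0^{-1}W\qquad\text{for all }k\ge0 .
\end{equation}

\smallskip
\noindent{\it Step 3. The energy of $\partial_tu$.} By \eqref{ibp}, \eqref{alg} and \eqref{G1}, if $\eta$ is small then
\[
\frac d{dt}\|\Delta_\tau u\|^2+c\|\Delta_\tau V\|^2\le-2e_\tau+C\|\Delta_\tau u\|^2+C\tau^2E .
\]
Integrate over $(t_0,t_1)$, divide by $\tau^2$, and let $\tau=2^{-k}\tau_0\to0$. In view of \eqref{flux}, for almost all $t_0$ and $t_1$,
\[
\|\partial_tu(t_1)\|^2+c\int_{t_0}^{t_1}\|\partial_tV\|^2dt\le\|\partial_tu(t_0)\|^2+C\tau_0^{-1}W+C\int_\sigma^1\|\partial_tu\|^2dt .
\]
Averaging over $t_0\in(\sigma+\tau_0,\bar\sigma)$ gives
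\begin{equation}\label{step3}
Z(\bar\sigma)\le C\tau_0^{-1}\Big(W+\int_\sigma^1\|\partial_tu\|^2dt\Big).
\end{equation}

To estimate the last integral, we start from $\int\partial_tu\cdot\Delta_\tau u\,\omega=-\B(S-G,\Delta_\tau u)$. By \eqref{alg},
\[
|S(A)||A-B|\le C(|V(A)|+|V(B)|)\,|V(A)-V(B)|,
\]
and by \eqref{E2}, $|\E(S,\Delta_\tau u)|\le CE^{1/2}\|\Delta_\tau u\|$. We use these bounds and \eqref{G0}, divide by $\tau$, and let $\tau\to0$. For almost every $t$ this gives
\[
\|\partial_tu\|^2\le CE^{1/2}\big(\|\partial_tV\|+\|\partial_tu\|\big).
\]
Therefore $\int_\sigma^1\|\partial_tu\|^2dt\le CY^{1/2}Z^{1/2}\le CW$, and \eqref{step3} implies \eqref{iter}.

\smallskip
\noindent{\it Step 4. Iteration.} Let $X_k=Y^{-1}Z(\frac12+2^{-k-2})$. This sequence is bounded, and $X_k\le C2^kX_{k+1}^{1-\theta}$ by \eqref{iter}. Hence
\[
X_0\le\prod_{k\ge0}(C2^k)^{(1-\theta)^k}\le C .
\]
Thus $Z(3/4)\le CY$. The bound for $\|V\|$ follows from $\sup_{[3/4,1]}E\le CZ(3/4)$.
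\end{proof}

To pass from time derivatives to space derivatives, we use the interior Calder\'on--Zygmund estimate of Diening--Kaplick\'y \cite{DK} for the stationary system. Let $p<s<3p$. If $U\in W^{1,p}(B_2)$ is a divergence-free weak solution of
\begin{equation}\label{stat}
\dv S(DU)-\nabla P=\dv H+f\qquad\text{in }B_2\subset\R^3,
\end{equation}
with $f=0$ and $H\in L^{s/(p-1)}(B_2)$ symmetric, their theorem gives $DU\in L^s(B_1)$ and
\begin{equation}\label{DK}
\int_{B_1}|DU|^s\le C_s\Big(\|U\|_{W^{1,p}(B_2)}^s+\int_{B_2}|H|^{\frac s{p-1}}+\|f\|_{L^2(B_2)}^{\frac s{p-1}}\Big).
\end{equation}
For $p<s\le6(p-1)$, the estimate \eqref{DK} then holds for every $f\in L^2(B_2)$. Indeed, solving the linear system $\dv D\psi=f1_{B_2}$ in $\R^3$ writes $f$ as the divergence of a symmetric tensor whose $L^6$-norm is at most $C\|f\|_{L^2(B_2)}$. Note that $p<12/5<6(p-1)<3p$.

\begin{lemma}\label{cont}
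For every approximate solution, the function $t\mapsto K_{\ell(t)}(u(t))$ is finite and continuous on $(0,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{qual}, $u$ is continuous in $L^2(\R^3)$ and $Du$ is continuous in $L^p(\R^3)$ for $t>0$. Apply \eqref{DK} with $s=6(p-1)$, $H=0$ and $f=\partial_tu+\dv G$. It shows that $\sup_x\|Du(t)\|_{L^{6(p-1)}(B_1(x))}$ is locally bounded in $t$, first for almost every $t$ and then for all $t$. Fix $s$ with $12/5<s<\min\{3,6(p-1)\}$. By interpolation and \eqref{korn}, the pair $(u,Du)$ is continuous in the uniformly local $L^{s^*}\times L^s$-norm. Since $s^*>12$ and $s>12/5$, H\"older's inequality also controls the effect of varying the side of the cubes.
\end{proof}

The next proposition is the estimate on a ball whose radius matches the size of the data.

\begin{prop}\label{ball}
Assume \eqref{A} and $\|u_0\|^2\le R^{-\kappa}$. Put $\Lambda=R^{-p/(2-p)}$, so that $R^{-\kappa}=\Lambda^2R^3$. Then
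\[
\Big(\fint_{B_{3R}(x_0)}|u(1)|^{12}\Big)^{\frac1{12}}+R\Big(\fint_{B_{3R}(x_0)}|Du(1)|^{\frac{12}5}\Big)^{\frac5{12}}\le C\Lambda .
\]
\end{prop}

\begin{proof}
By lower semicontinuity it suffices to prove the estimate at almost every time $t\in(3/4,1)$. With $x=x_0+Ry$, set
\[
U(y)=\Lambda^{-1}u(x,t),\qquad f(y)=\Lambda^{-1}\partial_tu(x,t),\qquad H(y)=(\Lambda R)^{-1}G(x,t).
\]
Since $\Lambda/R=\Lambda^{2/p}$, these functions satisfy \eqref{stat} in $\R^3$. Write $\langle y\rangle=(1+|y|^2)^{1/2}$. As $Y\le2\Lambda^2R^3$, Proposition \ref{energy} and Lemma \ref{key} give
\begin{equation}\label{norm}
\int\big(|U|^2+|DU|^p+|f|^2\big)\langle y\rangle^{-4}dy\le C .
\end{equation}
Let $s=12/5$ and $a(y)=\int_{B_1(y)}|DU|^s$. By Lemma \ref{cont}, $a$ is bounded. From \eqref{DK}, \eqref{korn} and \eqref{norm} we get
\begin{equation}\label{a}
a(y)\le C\langle y\rangle^{12}+C\int_{B_2(y)}|H|^{\frac s{p-1}}.
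\end{equation}

To estimate the last term, let $\gamma=2s/(p-1)$. Then $\gamma<12$, and $\gamma$ exceeds both $s+1$ and $2s/p+1$. On a unit cube $Q$, the inequality \eqref{korn} and the bound $K_1(u(t))\le C\eta$ imply
\[
\int_Q|u|^\gamma\le C\|Du\|_{L^s(Q)}^\gamma+C\|u\|_{L^{2s/p}(Q)}^\gamma\le C\eta\int_Q\big(|Du|^s+|u|^{2s/p}\big).
\]
The integral of $|G|^{s/(p-1)}$ over a ball of radius $2R$ is at most that of $|u|^\gamma$ over the concentric ball of radius $2R+2$. The unit cubes meeting the latter ball lie in the concentric ball of radius $6R$. Under our change of variables, each of $|G|^{s/(p-1)}$, $|Du|^s$ and $|u|^{2s/p}$ is multiplied by the same factor $\Lambda^{-2s/p}$. Hence
\[
\int_{B_2(y)}|H|^{\frac s{p-1}}\le C\eta\int_{B_6(y)}\big(|DU|^s+|U|^{2s/p}\big).
\]
We have $2s/p<24/7$. With norms taken over $B_6(y)$,
\[
\int_{B_6(y)}|U|^{\frac{24}7}\le\|U\|_{L^{12}}^{\frac{12}7}\|U\|_{L^2}^{\frac{12}7}\le\|U\|_{L^{12}}^s+\|U\|_{L^2}^6\le C\int_{B_6(y)}|DU|^s+C\langle y\rangle^{12}.
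\]
Thus \eqref{a} becomes
\[
a(y)\le C\langle y\rangle^{12}+C\eta\sup_{|y'-y|\le6}a(y').
\]
Multiply by $\langle y\rangle^{-12}$ and take the supremum over $y$. For small $\eta$ we obtain $a(y)\le C\langle y\rangle^{12}$. By \eqref{korn} and \eqref{norm}, it follows that $\|U\|_{L^{12}(B_3)}+\|DU\|_{L^{12/5}(B_3)}\le C$, which is the assertion.
\end{proof}

\section{\bf Existence of $L^q$-solutions}

The constant $\eta$ is now fixed. We first show that assumption \eqref{A} follows from smallness of the data.

\begin{lemma}\label{boot}
There is $\varepsilon_1>0$ such that every approximate solution with $\mu_T(u_0)\le\varepsilon_1$ satisfies
\[
[u]_t\le C\mu_t(u_0)^{3/4}\le\eta/2\qquad\text{for }0<t\le T .
\]
\end{lemma}

\begin{proof}
We may assume $u_0\ne0$. Let $t\le T$ be such that $\ell(t)\le\delta$ or $[u]_t\le\eta$. Rescale so that $t=1$, and write $\mu=\mu_1(u_0)$. Summing over unit balls, we find $C_1$ with
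\begin{equation}\label{C1}
\int|u_0|^2\omega_{x_0,R}\,dx\le C_1^2\mu^2R^3\qquad\text{for all }x_0\text{ and all }R\ge1 .
\end{equation}
We require $C_1\varepsilon_1\le1$ and choose $R\ge1$ so that $\Lambda=R^{-p/(2-p)}$ equals $C_1\mu$. Then $R\le\Lambda^{-1}$, and Proposition \ref{ball} applies at every center. It gives
\[
K_1(u(1))\le C\Lambda R^{1/4}\le C\mu^{3/4}.
\]
In the original variables, $K_{\ell(t)}(u(t))\le C\mu_t(u_0)^{3/4}$, and this is at most $\eta/2$ if $\varepsilon_1$ is small. The bound therefore holds as long as $\ell(t)\le\delta$. By Lemma \ref{cont}, the function $K_{\ell(t)}(u(t))$ cannot reach the value $\eta$ afterwards on $(0,T]$. So the bound holds for all $t\le T$.
\end{proof}

Next comes the covering argument. Let $\mathsf M$ be the uncentered Hardy--Littlewood maximal operator, and set
\[
g=(\mathsf M|u_0|^2)^{1/2},\qquad g_t=\min\{g,\,t^{(1-p)/2}\}.
\]
Since $q>2$, we have $\|g\|_{L^q}\le C\|u_0\|_{L^q}$.

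\begin{prop}\label{cover}
Let $u$ be an approximate solution with $\mu_T(u_0)\le\varepsilon_1$. For $0<t\le T$, $n\ge0$ and $b>0$,
\begin{align}
\int_{|x|\ge n}|u(t)|^q\,dx&\le C\int_{|x|\ge n}g_t^q\,dx,\label{Lq}\\
\int_{|u(t)|>b}|u(t)|^q\,dx&\le C\int\min\{g^q,\,b^{q-12}g^{12}\}\,dx,\label{equi}\\
\|u(t)\|_\M&\le C\|u_0\|_\M .\label{Mor}
\end{align}
\end{prop}

\begin{proof}
By scaling we may take $t=1$, and we assume $u_0\ne0$. Fix $x$. The function $R\mapsto\int|u_0|^2\omega_{x,R}$ is continuous, positive and increasing. By \eqref{C1} it is at most $1$ at $R=1$. Hence there is a unique $R_x\ge1$ with
\[
\int|u_0|^2\omega_{x,R_x}=R_x^{-\kappa}.
\]
Let $B^x=B_{R_x}(x)$ and $\Lambda_x=R_x^{-p/(2-p)}\le1$. Then
\[
\Lambda_x^2=R_x^{-3}\int|u_0|^2\omega_{x,R_x}\le C\sum_{k\ge0}2^{-k}\fint_{2^kB^x}|u_0|^2 .
\]
Together with Lemma \ref{boot} and Proposition \ref{ball}, this shows that
\begin{equation}\label{good}
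\Big(\fint_{3B^x}|u(1)|^{12}\Big)^{\frac1{12}}\le C\Lambda_x,\qquad\Lambda_x\le C\inf_{B^x}g_1,\qquad\Lambda_xR_x^\alpha\le C\|u_0\|_\M .
\end{equation}

Let $\Sigma\subset\R^3$ be compact. The finite Vitali lemma provides points $x_i\in\Sigma$ such that the balls $B^{x_i}$ are disjoint and the balls $3B^{x_i}$ cover $\Sigma$. By \eqref{good},
\begin{equation}\label{sum}
\int_\Sigma|u(1)|^s\le C\sum_i|B^{x_i}|\,\Lambda_{x_i}^s\qquad\text{for }1\le s\le12 .
\end{equation}
If $\Sigma\subset\{|x|\ge n\}$, then at least half of each $B^{x_i}$ lies in $\{|x|\ge n\}$. So \eqref{sum} with $s=q$ and \eqref{good} give \eqref{Lq}, as $\Sigma$ is arbitrary. In the same way, \eqref{equi} follows from
\[
\int_{3B^x\cap\{|u(1)|>b\}}|u(1)|^q\le C|B^x|\min\{\Lambda_x^q,\,b^{q-12}\Lambda_x^{12}\}.
\]

For \eqref{Mor}, let $\Sigma$ be a closed ball of radius $R_0$. If $R_x\ge R_0$ for some $x\in\Sigma$, then $\Sigma\subset3B^x$, and
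\[
R_0^{\alpha-1}\|u(1)\|_{L^3(\Sigma)}\le C\|u(1)\|_{L^q(3B^x)}\le C\Lambda_xR_x^\alpha\le C\|u_0\|_\M .
\]
Otherwise all $B^{x_i}$ lie in $2\Sigma$, and \eqref{sum} gives $\int_\Sigma|u(1)|^3\le C\int_{2\Sigma}g^3$. On $2\Sigma$ we have
\[
g\le\big(\mathsf M(1_{4\Sigma}|u_0|^2)\big)^{1/2}+CR_0^{-\alpha}\|u_0\|_\M .
\]
Since $\mathsf M$ is bounded on $L^{3/2}$, we get $\int_{2\Sigma}g^3\le CR_0^{3-3\alpha}\|u_0\|_\M^3$. This proves \eqref{Mor}.
\end{proof}

\begin{prop}\label{comp}
Let $u^k$ be approximate solutions with parameters $\delta_k\to0$. Suppose that their data $u_0^k$ are bounded in $\M$, converge to $u_0$ in $L^2_{loc}$, and satisfy $\mu_T(u_0^k)\le\varepsilon_1$. Then a subsequence converges in $C([0,T];L^2_{loc})$ to a weak solution $u$ with data $u_0$, which has property {\rm(iii)} of Theorem \ref{thm1}. If $u_0^k\to u_0$ in $L^q$, the subsequence converges in $C([0,T];L^q)$.
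\end{prop}

\begin{proof}
Take $T=1$ and $\omega=\omega_{0,1}$. In this proof the constants may depend on $\sup_k\|u_0^k\|_\M$. By \eqref{Mor} and Proposition \ref{energy}, $u^k(t)$ is uniformly bounded in $\M$ and $V^k$ is bounded in $L^2(0,1;L^2(\omega))$.

Fix $t_0>0$. By Lemma \ref{boot}, $K_1(u^k(t))$ is uniformly bounded on $[t_0,1]$. Finitely many rescaled applications of Lemma \ref{key} show that $\partial_tu^k$ is bounded in $L^\infty(t_0,1;L^2(\omega))$ and that $\partial_tV^k$ is bounded in $L^2(t_0,1;L^2(\omega))$. We use the theorems of Rellich and Arzel\`a--Ascoli, together with the integrability of $\omega$. Along a subsequence, $u^k\to u$ in $C([t_0,1];L^4(\omega))$ for every $t_0>0$. Hence $G^k\to u\otimes u$ in $C([t_0,1];L^2(\omega))$.

For $w=u^k-u^j$, \eqref{ibp} and \eqref{alg} give
\[
c\int_{t_0}^1\|V^k-V^j\|^2dt\le\|w(t_0)\|^2+\int_{t_0}^1\big(|\E(S^k-S^j,w)|+|\B(G^k-G^j,w)|\big)\,dt .
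\]
The right side tends to zero by \eqref{E1} and \eqref{E2}, because $Dw$ is bounded in $L^2(\omega)$ on $[t_0,1]$. Thus $Du^k\to Du$ in $L^p(t_0,1;L^p(\omega))$. We may therefore pass to the limit in \eqref{app} and in all the bounds above.

It remains to treat $t=0$. The tensors $S^k-G^k$ are bounded in $L^{3/2}(0,1;L^{3/2}(\omega))$. By Lemma \ref{pres},
\[
\Big|\int(u^k(t)-u_0^k)\cdot\varphi\,dx\Big|\le C_\varphi t^{1/3}\qquad\text{for all }\varphi\in C_c^\infty(\R^3).
\]
By \eqref{en}, $\|u^k(t)\|^2\le\|u_0^k\|^2+C\ell(t)$, so that
\[
\|u^k(t)-u_0^k\|^2\le C\ell(t)-2\int(u^k(t)-u_0^k)\cdot u_0^k\,\omega\,dx .
\]
The set $\{u_0^k\}$ is relatively compact in $L^2(\omega)$. Hence the right side tends to zero as $t\to0$, uniformly in $k$. It follows that $u^k\to u$ in $C([0,1];L^2(\omega))$ and $u(0)=u_0$.

Finally, suppose that $u_0^k\to u_0$ in $L^q$. Then the functions $g^k=(\mathsf M|u_0^k|^2)^{1/2}$ converge in $L^q$, because $|g^k-g|\le(\mathsf M|u_0^k-u_0|^2)^{1/2}$. By \eqref{Lq} and \eqref{equi}, the functions $|u^k(t)|^q$ are tight and equi-integrable, uniformly in $k$ and $t$. This improves the convergence to $C([0,1];L^q)$.
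\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Let $\varepsilon_0=\varepsilon_1/2$. Choose divergence-free $u_0^k\in C_c^\infty(\R^3)$ converging to $u_0$ in $L^q$, and let $\delta_k=1/k$. Then $\mu_t(u_0^k)\to\mu_t(u_0)$ for every $t$, so Proposition \ref{comp} applies. It gives a weak solution in $C([0,T];L^q)$ with property (iii). The bounds in (i) and (ii) follow from \eqref{Lq} with $n=0$ and from Lemma \ref{boot}, by lower semicontinuity.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
If $\|u_0\|_{L^q}$ is small, the approximations above are admissible for every $T$. A diagonal argument gives a global solution. Passing to the limit in \eqref{Lq}, we get
\[
\|u(t)\|_{L^q}\le C\big\|\min\{g,t^{(1-p)/2}\}\big\|_{L^q}.
\]
This tends to zero as $t\to\infty$ by dominated convergence.
\end{proof}

\section{\bf Uniqueness}

We need a version of \eqref{cube} in which only one of the two fields is regular. In the next lemma, $\|\cdot\|_s$ denotes the norm of $L^s(Q)$.

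\begin{lemma}\label{rough}
Let $Q$ be a unit cube and $L\ge1$. Let $u,v\in W^{1,p}(Q)$ satisfy
\[
\|u\|_{12}+\|Du\|_{12/5}\le\beta\le1,\qquad\|v\|_q\le L .
\]
Put $w=v-u$ and $d_Q=\|V(Dv)-V(Du)\|_2$. Then
\begin{equation}\label{r1}
\big\|(|u|+|v|)\,w\big\|_2\le C_L\big(d_Q+\|w\|_2\big),
\end{equation}
and, for every $\nu>0$,
\begin{equation}\label{r2}
\int_Q|u||w||Dw|\le\nu d_Q^2+C_{L,\nu}\big(\beta d_Q^2+\|u\|_3\|w\|_2^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $Dw=A_1+A_2$, where $A_1=Dw$ on $\{|Dw|\le|Du|\}$ and $A_1=0$ elsewhere. By \eqref{alg},
\[
|A_1|\le C|Du|^{\frac{2-p}2}|V(Dv)-V(Du)|,\qquad|A_2|^p\le C|V(Dv)-V(Du)|^2 .
\]
Hence
\begin{equation}\label{A12}
\|A_1\|_r\le Cd_Q,\qquad\|A_2\|_p\le Cd_Q^{2/p}.
\end{equation}
By Reshetnyak's representation formula \cite{Re}, there is an infinitesimal rigid motion $\bar w$ with $\|\bar w\|_\infty\le C\|w\|_1$ such that $\tilde w=w-\bar w$ satisfies
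\[
|\tilde w(x)|\le C\int_Q\frac{|Dw(y)|}{|x-y|^2}\,dy=w_1(x)+w_2(x).
\]
Here $w_i$ is the contribution of $A_i$. The Hardy--Littlewood--Sobolev inequality and \eqref{A12} give $\|w_1\|_{r^*}\le Cd_Q$ and $\|w_2\|_{p^*}^{p/2}\le Cd_Q$. Distinguishing the cases $w_2\le w_1$ and $w_2>w_1$, we see that
\[
|\tilde w|\le2w_1+2w_2^{p/2}|\tilde w|^{1-p/2}.
\]
Now $\|\tilde w\|_q\le CL$ and $\frac p{2p^*}+\frac{2-p}{2q}=\frac1{r^*}$. So H\"older's inequality yields
\begin{equation}\label{wt}
\|\tilde w\|_{r^*}\le C_Ld_Q .
\end{equation}
This proves \eqref{r1}, because $1/q+1/r^*<1/2$.

By \eqref{A12} and Young's inequality,
\[
\int_Q|u||w||Dw|\le\nu d_Q^2+C_\nu\Big(\big\||u||w|\big\|_{r'}^2+\big\||u||w|\big\|_{p'}^{p'}\Big).
\]
We treat $\tilde w$ and $\bar w$ separately. Using \eqref{exp}, \eqref{wt} and the identity $\frac{2p'-2}q+\frac2{r^*}=1$, we get
\[
\big\||u||\tilde w|\big\|_{r'}^2+\big\||u||\tilde w|\big\|_{p'}^{p'}\le\big(\|u\|_q^2+\|u\|_q^{p'}\|\tilde w\|_q^{p'-2}\big)\|\tilde w\|_{r^*}^2\le C_L\beta d_Q^2 .
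\]
Since $r',p'\in(2,4)$ and $\|\bar w\|_\infty\le C\|w\|_2\le CL$, the same two terms with $\bar w$ in place of $\tilde w$ are at most $C_L\|u\|_4^2\|w\|_2^2$. Finally, $\|u\|_4^2\le\|u\|_3\|u\|_6\le\|u\|_3$. This proves \eqref{r2}.
\end{proof}

\begin{prop}\label{uniq}
For every $L\ge1$ there is $\beta_L\in(0,1]$ with the following property. Let $u,v$ be weak solutions on $[0,T]$ with the same data. Suppose that $[u]_T\le\beta_L$, and that $\|v(t)\|_{L^q(Q)}\le L$ for all $t\in(0,T]$ and all cubes $Q$ of side $\ell(t)$. Then $u=v$.
\end{prop}

\begin{proof}
By scaling we take $T=1$. Let $\omega=\omega_{0,R}$ with $R\ge1$, and set
\[
w=v-u,\qquad y(t)=\|w(t)\|^2,\qquad\mathcal D(t)=\|V(Dv)-V(Du)\|^2 .
\]
The function $y$ is continuous and $y(0)=0$.

\smallskip
\noindent{\it Step 1. The energy identity.} Fix $t_0>0$. For $t\ge t_0$, the norms $\|v(t)\|_{L^q(Q)}$ over unit cubes are uniformly bounded. Since $2p'-p=pq/3$, H\"older's inequality and \eqref{korn} give
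\[
\int_Q|v|^{2p'}\le\|v\|_{L^q(Q)}^{2p'-p}\|v\|_{L^{p^*}(Q)}^p\le C_{L,t_0}\Big(1+\int_Q|Dv|^p\Big).
\]
Hence $F_v=S(Dv)-v\otimes v$ belongs to $L^{p'}(t_0,1;L^{p'}(\omega))$, and so does $\Pi F_v$. The field
\[
v(t)-v(t_0)-\int_{t_0}^t(\dv F_v-\nabla\Pi F_v)\,dt'
\]
is curl-free and divergence-free. It is therefore harmonic, and equal to its convolution with a radial mollifier of any radius $n$. At a fixed point, this convolution is $O(n^{-\alpha})+O(n^{-1+1/p'})$ as $n\to\infty$, by the Morrey bound and the weighted bound. So the field vanishes, that is, $\partial_tv=\dv F_v-\nabla\Pi F_v$. The same holds for $u$.

We mollify the difference of the two equations in space, apply \eqref{ibp}, and remove the mollification. This shows that $y$ is locally absolutely continuous on $(0,1]$ and that $\frac12y'=-\B(F_v-F_u,w)$. By \eqref{alg}, \eqref{SV}, \eqref{E2} and Young's inequality,
\begin{equation}\label{u1}
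y'+c\mathcal D\le Cy+CR^{-\kappa}+2|\B(F,w)|,\qquad F=v\otimes v-u\otimes u .
\end{equation}

\smallskip
\noindent{\it Step 2. The convective term.} We have $F=u\otimes w+w\otimes u+w\otimes w$ and $|F|\le(|u|+|v|)|w|$. For almost every $t$, Step 1 gives $w\in L^{2p'}(\omega)$ and $Dw\in L^p(\omega)$, so that
\[
\int w\otimes w:Dw\,\omega=-\frac12\int|w|^2w\cdot\nabla\omega .
\]
Using \eqref{E1} with $s=2$, we obtain
\[
|\B(F,w)|\le2\int|u||w||Dw|\,\omega\,dx+CR^{-1}\big\|(|u|+|v|)w\big\|\,\|w\| .
\]
Rescale by $\lambda=\ell(t)$, so that the weight has radius $R/\ell(t)\ge1$. Apply Lemma \ref{rough} on unit cubes, sum, and return to the original variables. This gives
\[
|\B(F,w)|\le(C\nu+C_{L,\nu}\beta_L)\mathcal D+C_{L,\nu}\Big(\frac{\ell(t)}t\,y+\Theta\Big),
\]
where
\[
\Theta(t)=\min\Big\{\frac{\beta_L}t\,y(t),\ \frac1{\ell(t)}\int(|u|^3+|v|^3)\,\omega\,dx\Big\}.
\]
We fix $\nu$ small and then take $\beta_L$ small. Then \eqref{u1} becomes
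\begin{equation}\label{u2}
y'\le C_Lt^{\frac{1-p}2}y+C_L\Theta+CR^{-\kappa},
\end{equation}
with constants independent of $R$ and $\beta_L$.

\smallskip
\noindent{\it Step 3. Conclusion.} By the Morrey bound, $\int(|u|^3+|v|^3)\omega$ is bounded in time. We first use the second bound for $\Theta$. Since $\int_0^t\ell^{-1}=Ct^{(p-1)/2}$, Gronwall's lemma gives $y(t)=O(t^{(p-1)/2})$ for each fixed $R$.

Let $\zeta=(p-1)/4$, and decrease $\beta_L$ so that $C_L\beta_L\le\zeta$. Then $t^{-\zeta}y(t)\to0$ as $t\to0$. With the first bound for $\Theta$, \eqref{u2} implies
\[
(t^{-\zeta}y)'\le C_Lt^{\frac{1-p}2}\,t^{-\zeta}y+CR^{-\kappa}t^{-\zeta}.
\]
Hence $y(t)\le C_LR^{-\kappa}$ on $[0,1]$, with a constant independent of $R$. As $R\to\infty$, the weight $\omega_{0,R}$ increases to $1$, while $R^{-\kappa}\to0$. Therefore $w=0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Let $v_1,v_2$ be the two solutions. By continuity in $L^2_{loc}$ and Fatou's lemma, there is $L\ge1$ with $\|v_i(t)\|_{L^q}\le L$ for every $t$. Let $[0,t_1]$ be the largest interval on which they agree, and suppose that $t_1<T$. Let $u$ be the solution given by Theorem \ref{thm1} for the data $v_1(t_1)\in L^q$. By (ii), $[u]_\tau\le\beta_L$ for some $\tau\in(0,T-t_1)$. Proposition \ref{uniq} shows that $v_1(t_1+\cdot)=u=v_2(t_1+\cdot)$ on $[0,\tau]$. This contradicts the choice of $t_1$.

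Now let $u_0^k\to u_0$ in $L^q$, with all data satisfying \eqref{small}, and let $u^k$ and $u$ be the corresponding solutions. By the proof of Theorem \ref{thm1}, there are approximate solutions $\tilde u^k$ with $\delta_k\le1/k$, $\mu_T(\tilde u^k(0))\le\varepsilon_1$ and $\|\tilde u^k-u^k\|_{C([0,T];L^q)}\le1/k$. By Proposition \ref{comp} and uniqueness, every subsequence of $\tilde u^k$ has a further subsequence converging to $u$ in $C([0,T];L^q)$. Hence $u^k\to u$ in this space.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm3}]
Let $u_0^k=\mathbb P(1_{B_k(0)}u_0)\in L^2_\sigma$. Calder\'on--Zygmund operators are bounded on $\M$ (see \cite{CF}), so $\|u_0^k\|_\M\le C\|u_0\|_\M$. In $B_k(0)$, the field $u_0^k-u_0$ is curl-free and divergence-free. By the mean value property it is $O(k^{-\alpha})$ on $B_{k/2}(0)$. Thus $u_0^k\to u_0$ in $L^2_{loc}$.

If $\|u_0\|_\M$ is small, Proposition \ref{comp} applies for every $T$, and a diagonal argument gives a global weak solution $u$. By \eqref{Mor} and Lemma \ref{boot},
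\[
\|u(t)\|_\M\le C\|u_0\|_\M,\qquad\sup_T[u]_T\le C\|u_0\|_\M^{3/4}\le\beta_1\le1 .
\]
Any weak solution $v$ with $\sup_T[v]_T\le1$ satisfies the hypothesis of Proposition \ref{uniq} with $L=1$. So if it has the same data, it equals $u$. If $u_0$ is homogeneous of degree $-\alpha$, this applies to $v=u^\lambda$ for every $\lambda>0$, and hence $u$ is self-similar.
\end{proof}

\end{document}
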